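\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}

\begin{document}

\title{On the number of unitriangular factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a null-homotopic map into $\SL_n(\C)$, either continuous on a
$d$-dimensional metrizable space or holomorphic on a $d$-dimensional Stein
space. By theorems of Vaserstein and of Ivarsson and Kutzschebauch, $f$ is a
product of a bounded number of unitriangular maps of the same kind. We show
that in both cases the optimal number is $d/(n-1)+O(1)$, with explicit upper
and lower bounds differing by at most $3$. For $n=2$ and $d\geq3$ it is
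exactly $2\lfloor d/2\rfloor+4$.
\end{abstract}

\maketitle

\section{Introduction}

Dimension means covering dimension for metrizable spaces and complex dimension
for Stein spaces. Stein spaces are reduced and second countable. We fix
$n\geq2$ and write $U^-$, $U^+$ and $T$ for the lower unitriangular, upper
unitriangular and diagonal subgroups of $\SL_n(\C)$. A \emph{factorization of
length $K$} of a map $f\colon X\to\SL_n(\C)$ is a representation
$f=M_1\cdots M_K$, where $M_j$ maps $X$ into $U^-$ for odd $j$ and into $U^+$
for even $j$. Our subject is the quantitative form of the following theorem.
Its continuous part is due to Vaserstein \cite{V}. Its holomorphic part, which
answered a question of Gromov \cite{G}, is due to Ivarsson and Kutzschebauch
\cite{IK1}.

\medskip\noindent
{\bf Factorization Theorem.} {\em A null-homotopic continuous (resp.,
holomorphic) map from a metrizable (resp., Stein) space of dimension $\leq d$
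into $\SL_n(\C)$ has a continuous (resp., holomorphic) factorization whose
length is bounded in terms of $n$ and $d$.}

\medskip
Let $K_{\mathcal C}(n,d)$ and $K_{\mathcal O}(n,d)$ be the least such bounds in
the continuous and the holomorphic case. The problem is to find these numbers,
see \cite{IK2}. We prove the following.

\begin{thm}
Let $d\geq2$, let $q=\lceil (d-1)/(2n-2)\rceil$, and let $K$ be either
$K_{\mathcal C}(n,d)$ or $K_{\mathcal O}(n,d)$. Then:
\begin{itemize}
\item[(a)] $K\leq 2q+5$, and $K\leq 2q+4$ if $n=2$;
\item[(b)] $K\geq 2\lfloor d/(2n-2)\rfloor+4$, provided $d\neq 2n-2$.
\end{itemize}
\end{thm}

One always has $K\geq4$, because $U^-U^+U^-$ contains no diagonal matrix other
than $1$. So the theorem confines $K$ to an interval of length at most $3$ for
all $n$ and $d\geq 2$, and of length at most $1$ if $d>2n-2$ is congruent to
$0$ or $1$ modulo $2n-2$. For $n\geq3$ we do not determine the exact value. For
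$n=2$ we have $q=\lfloor d/2\rfloor$, and the two bounds meet.

\begin{cor}
$K_{\mathcal C}(2,d)=K_{\mathcal O}(2,d)=2\lfloor d/2\rfloor+4$ for every
$d\geq3$.
\end{cor}

Ivarsson and Kutzschebauch \cite{IK2} showed that, for holomorphic maps into
$\SL_2(\C)$, the optimal lengths in dimensions one and two are $4$ and $5$. In
particular, the value $d=2$ has to be excluded above. Brudnyi \cite{Br}
extended their upper bounds to all $n$. It follows from results of Dennis and
Vaserstein \cite{DV} that six factors suffice when $n$ is large enough compared
with $d$. That is one less than Theorem 1.1 gives, but their threshold for $n$
depends on the bound in the Factorization Theorem, whereas we get seven factors
as soon as $d\leq 2n-1$. For general $n$ and $d\geq3$ we know of no earlier
explicit upper bound.

The same argument estimates the number of exponential factors. Phillips
\cite{P} proved that the $C^*$-exponential rank of $C(X)\otimes M_n$ is bounded
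in terms of $n$ and $\dim X$, and that it is unbounded as $\dim X$ grows.

\begin{cor}
Let $d$ and $q$ be as in Theorem 1.1. A null-homotopic holomorphic map from a
Stein space of dimension $\leq d$ into $\SL_n(\C)$ is a product of $q+3$
exponentials of holomorphic maps. If $X$ is a compactum with $\dim X\leq d$,
the $C^*$-exponential rank of $C(X)\otimes M_n$ is at most $q+2$.
\end{cor}

Indeed, in a factorization of length $2q+5$ we can move all lower factors to
the right. This leaves $q+2$ conjugates of upper factors and one lower factor,
and each unipotent map has a logarithm. For the second statement, split off a
scalar exponential, apply Proposition 3.1 below, and multiply the factors in
pairs using (3.1).

The lower bound comes from an explicit map. Let $Q$ be the variety of rank one
idempotent $n\times n$ matrices, and fix an orthogonal projection $p_0\in Q$.
We shall see that the map
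\begin{equation}\label{example}
f(p_1,\dots,p_k,z)=\prod_{j=1}^k e^{2\pi izp_j}e^{-2\pi izp_0},
\qquad (p_1,\dots,p_k,z)\in Q^k\times\C,
\end{equation}
has no continuous factorization of length $2k+3$. Its domain is a smooth affine
variety of dimension $k(2n-2)+1$. Thus Corollary 1.2 remains true for Stein
manifolds when $d$ is odd. To save one more dimension we restrict $f$ to a
singular subvariety, so for even $d$ we do not claim the exact value in the
class of manifolds.

\medskip
The upper bound is obtained by the method that Tuncali and Valov
\cite[Section 2]{TV} used for the parametric Hurewicz theorem. To each point
$x$ of a $d$-dimensional space one attaches a class $\mathcal C(x)$ which is
stable under small changes of $x$. One proves a general position statement for
$d$-parameter families at a single point, and a selection theorem then gives a
global solution. Here $\mathcal C(x)$ consists of deformations of a path from
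$1$ to $f(x)$ into a short path. The set to be avoided is formed by the stable
manifolds of long geodesics, and its codimension is computed as in Bott
\cite{Bo}. Bounds on the size of homotopies were studied earlier by Calder and
Siegel \cite{CS} and, for spheres, by Siegel and Williams \cite{SW}. What makes
our count nearly exact is that length is measured by the spread of the
spectrum. The passage from continuous to holomorphic factorizations by an Oka
principle is the idea of \cite{IK1}. We apply it to a different family of
varieties, for which no factors are lost.

\section{Some preliminary results}

We begin with the selection theorem. It is the finite-dimensional form of
Uspenskij's theorem \cite{U}, and we include the proof.

\begin{lem}
Let $X$ be metrizable with $\dim X\leq d$, let $E$ be a topological space, and
let $\mathcal C(x)\subset E$, $x\in X$, be nonempty $(d-1)$-connected sets such
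that $\{(x,e):e\in\mathcal C(x)\}$ is open in $X\times E$. Then there is a
continuous $h\colon X\to E$ with $h(x)\in\mathcal C(x)$ for all $x$.
\end{lem}

\begin{proof}
Given locally finite open covers $\mathcal W_0,\dots,\mathcal W_k$ of $X$, let
$N_k$ be the following simplicial complex. Its vertices are the members of
these covers. Its simplices are the sets of vertices, at most one from each
cover, whose closures have a common point. Let $N_k(x)$ be the finite
subcomplex spanned by the members whose closures contain $x$. We construct, for
$k\leq d$, such covers and maps $h_k\colon N_k\to E$ with
$h_k(N_k(x))\subset\mathcal C(x)$, starting from $N_{-1}=\emptyset$.

Since $\dim N_{k-1}(x)\leq d-1$, the restriction of $h_{k-1}$ to $N_{k-1}(x)$
extends to a map $c_x$ from the cone over $N_{k-1}(x)$ into $\mathcal C(x)$.
For all $x'$ in some neighborhood $O_x$ of $x$, we have
$N_{k-1}(x')\subset N_{k-1}(x)$ and the image of $c_x$ lies in
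$\mathcal C(x')$. Choose $\mathcal W_k$ so that the closure of each
$W\in\mathcal W_k$ lies in some $O_x$. The link of $W$ in $N_k$ is then
contained in $N_{k-1}(x)$, and we define $h_k$ on the star of $W$ by $c_x$.

As $\dim X\leq d$, there is a locally finite open cover
$\mathcal V_0\cup\dots\cup\mathcal V_d$ in which each $\mathcal V_k$ is a
disjoint family refining $\mathcal W_k$. A partition of unity subordinate to it
defines $\kappa\colon X\to N_d$ with $\kappa(x)\in N_d(x)$. Put
$h=h_d\circ\kappa$.
\end{proof}

A Stein space of dimension $d$ has covering dimension $2d$, so Lemma 2.1 alone
would lose a factor of two. To avoid this we need the results listed below. A
\emph{stratification} is a finite filtration by closed analytic subsets with
smooth successive differences. The components of these differences are the
strata.

\begin{itemize}
\item[(S1)] A stratified Stein space has a locally finite triangulation in
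which every stratum is a union of open simplices \cite{L}.
\item[(S2)] If a sheaf $\mathcal F$ of abelian groups on a Stein space $X$ is
locally constant on each stratum of a stratification, then
$H^j(X;\mathcal F)=0$ for $j>\dim X$. This is \cite[Theorem 10.3.8]{KS},
applied to the direct image of $\mathcal F$ under a proper injective
holomorphic map into a Euclidean space.
\item[(S3)] A connected complex manifold whose tangent spaces are spanned by
complete holomorphic vector fields is an Oka manifold \cite[Section 5.6]{F2}.
\item[(S4)] Let $Z\to X$ be a holomorphic submersion onto a stratified Stein
space which, over each stratum, is a holomorphic fiber bundle with Oka fiber.
Then each continuous section is homotopic to a holomorphic one
\cite{F1}, \cite[Theorem 5.4.4]{F2}.
\end{itemize}

\begin{lem}
Let $d\geq2$ and let $X$ be a stratified Stein space of dimension $\leq d$,
triangulated as in {\rm (S1)}. Suppose that $Z\subset X\times\C^N$ is open and
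is a fiber bundle with connected fiber over each stratum. Then any continuous
section of $Z$ over the skeleton $X^{(d)}$ agrees on $X^{(d-1)}$ with a
continuous section over $X$.
\end{lem}

\begin{proof}
Let $s$ be a section over $X^{(j)}$, where $j\geq d$. It suffices to extend $s$
to $X^{(j+1)}$ after changing it inside the $j$-simplices. Since $Z$ is open,
$s$ extends to a regular neighborhood $O$ of $X^{(j)}$. For every open simplex
$\sigma$ the set $O\cap\sigma$ is simply connected, because $j\geq2$. Hence the
groups $\pi_j(Z_x,s(x))$, $x\in O\cap\sigma$, are canonically identified. Call
this group $\mathcal F(\sigma)$.

Let $\sigma$ be a face of $\tau$. A sphere in $Z_x$, $x\in O\cap\sigma$,
translated by $s(x')-s(x)$, lies in $Z_{x'}$ for all $x'\in O\cap\tau$ near
$x$. This gives homomorphisms $\mathcal F(\sigma)\to\mathcal F(\tau)$ which are
compatible with composition. They are isomorphisms when $\sigma$ and $\tau$ lie
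in one stratum. So $\mathcal F$ is a sheaf as in (S2). Its cohomology is that
of the cochain complex $\prod_\sigma\mathcal F(\sigma)$, which is the \v{C}ech
complex of the cover by open stars.

For a $(j+1)$-simplex $\tau$, push its boundary slightly into $O\cap\tau$. The
restriction of $s$ to this sphere defines $o(\tau)\in\mathcal F(\tau)$, and $s$
extends over $\tau$ if $o(\tau)=0$. The cochain $o$ is a cocycle. To see this,
push the boundary of a $(j+2)$-simplex slightly into its interior, where $Z$ is
a bundle. The images of the $o(\tau)$ then form the usual obstruction cocycle
of the pushed copy. In the same way, changing $s$ on small balls in the
$j$-simplices by a cochain $c$ changes $o$ by the coboundary of $c$. By (S2),
$H^{j+1}(X;\mathcal F)=0$, so we can arrange that $o=0$.
\end{proof}

\section{Short homotopies}

For a traceless Hermitian matrix $h$, let $\sigma(h)$ be the difference between
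its largest and smallest eigenvalues. This is a norm. The map
$h\mapsto e^{ih}$ is a diffeomorphism of $\{\sigma(h)<2\pi\}$ onto an open
subset of $\SU(n)$, and on this subset we put $|e^{ih}|=\sigma(h)$. If
$|u|+|v|<2\pi$, then $|uv|$ is defined and
\begin{equation}\label{triangle}
|uv|\leq|u|+|v|.
\end{equation}
Indeed, write $u=e^{ia}e^{ih}$ and $v=e^{ib}e^{ih'}$ with $a,b$ real and
$h,h'$ Hermitian of operator norms $|u|/2$ and $|v|/2$. Then $e^{ih}e^{ih'}$
moves each unit vector by a spherical distance at most $(|u|+|v|)/2<\pi$. So it
equals $e^{il}$ with $\|l\|\leq(|u|+|v|)/2$. The trace of $l+a+b$ lies in
$2\pi\mathbb Z$ and varies continuously as $u$ and $v$ are contracted to $1$.
Hence it is zero, and \eqref{triangle} follows.

\begin{pro}
Let $X$ be metrizable with $\dim X\leq d\leq 2q(n-1)+1$, and let $r=2q+3$.
Every null-homotopic map $u\colon X\to\SU(n)$ is a product $v_1\cdots v_r$ of
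continuous maps with $|v_j(x)|<\pi$ for all $x$ and $j$.
\end{pro}

\begin{proof}
Call a path $\gamma\colon[0,1]\to\SU(n)$ \emph{short} if
\[
|\gamma(j/r)^{-1}\gamma(t)|<\pi\qquad\text{for }0\leq j<r,\quad
j/r\leq t\leq(j+1)/r.
\]
This is an open condition. For $g\in\SU(n)$, let $\Omega_g$ be the space of
paths from $1$ to $g$, and let $S_g\subset\Omega_g$ consist of the short ones.
We first study one fixed $g$, using broken geodesics as in
\cite[\S16]{M}.

Fix $\varepsilon<1$ so small that $t\mapsto e^{ith}$, $0\leq t\leq1$, is the
unique minimal geodesic and has no conjugate points whenever
$\sigma(h)\leq\varepsilon$. For a multiple $N$ of $r$, let $W$ be the manifold
of sequences $w=(w_0,\dots,w_N)$ with $w_0=1$, $w_N=g$ and
$w_{j-1}^{-1}w_j=e^{ih_j}$, $\sigma(h_j)<\varepsilon$. We regard $w$ as a
broken geodesic and define its \emph{speed} to be $N\max_j\sigma(h_j)$. By
\eqref{triangle}, a point of $W$ of speed $<r\pi$ is a short path. Let $\Phi_t$
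be the negative gradient flow of the energy
$\frac12\sum_j\operatorname{tr}h_j^2$ on $W$.

\begin{lem}
The speed does not increase along $\Phi_t$. In particular, the forward
trajectories are defined for all time and are relatively compact in $W$.
\end{lem}

\begin{proof}
The flow is given by $\dot w_j=w_j\,i(h_{j+1}-h_j)$ for $0<j<N$. With the
convention $h_0=h_1$, $h_{N+1}=h_N$, we obtain
\[
w_{j-1}(t)^{-1}w_j(t)=e^{ith_{j-1}}\,e^{i(1-2t)h_j}\,e^{ith_{j+1}}+O(t^2).
\]
By \eqref{triangle}, $|w_{j-1}(t)^{-1}w_j(t)|\leq\max_l\sigma(h_l)+O(t^2)$ for
small $t>0$. So the upper right derivative of the speed is never positive.
\end{proof}

\begin{lem}
The points of $W$ whose speed stays $\geq r\pi$ along the flow lie in a
countable union of immersed submanifolds of codimension $>d$.
\end{lem}

\begin{proof}
The critical points of the energy are the geodesics $e^{ith}$ in $W$, where
$e^{ih}=g$. Such a geodesic has speed $\sigma(h)$. Let
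$2\pi\theta_1\geq\dots\geq2\pi\theta_n$ be the eigenvalues of $h$. By
\cite{Bo} or \cite[\S\S15, 16, 23]{M}, its index is
\[
2\sum_{a<b}\#\{m\in\mathbb Z:0<m<\theta_a-\theta_b\},
\]
and its nullity is twice the number of pairs $a<b$ for which
$\theta_a-\theta_b$ is a positive integer. The nullity equals the dimension of
the orbit of $h$ under the centralizer of $g$. Hence the energy is a
Morse--Bott function. Each trajectory converges to a critical point, and the
stable manifold of a critical orbit has codimension equal to its index.

Suppose $\sigma(h)\geq r\pi$. Then $\theta_1-\theta_n>q+1$, so the pair $(1,n)$
contributes at least $q+1$ to the sum. For $1<a<n$, the pairs $(1,a)$ and
$(a,n)$ together contribute at least $\theta_1-\theta_n-2>q-1$, and therefore
at least $q$. The index is thus at least $2q(n-1)+2>d$.
\end{proof}

\begin{lem}
The pair $(\Omega_g,S_g)$ is $d$-connected.
\end{lem}

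\begin{proof}
Let $\varphi\colon(D^m,\partial D^m)\to(\Omega_g,S_g)$, $m\leq d$. We deform it
into $S_g$ through maps of pairs. The ball $\{\sigma(h)<\pi\}$ is convex, so
linear interpolation of logarithms deforms short paths, within $S_g$, into
broken geodesics with $r$ pieces. By the homotopy extension property we may
assume that $\varphi(\partial D^m)$ consists of such broken geodesics. For
large $N$, replace every path by the inscribed broken geodesic with $N$ pieces.
This does not change $\varphi|\partial D^m$. Now $\varphi$ takes values in $W$,
and the points of $\varphi(\partial D^m)$ have speed $<r\pi$.

By Lemma 3.3 and transversality, after a small perturbation every point of
$\varphi(D^m)$ reaches speed $<r\pi$ along the flow. By Lemma 3.2 and
compactness, there is one time at which all of them have done so. The boundary
keeps speed $<r\pi$ throughout.
\end{proof}

We now let the endpoint vary. A null-homotopy of $u$ is a continuous family
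$\gamma_x\in\Omega_{u(x)}$. Let $E$ be the space of maps
$H\colon[0,1]^2\to\SU(n)$ with $H(s,t)=1$ whenever $s=0$ or $t\in\{0,1\}$. Put
\[
\mathcal C(x)=\{H\in E:\text{ the path }t\mapsto\gamma_x(t)H(1,t)
\text{ is short}\}.
\]
The graph of $\mathcal C$ is open. Multiplication by $\gamma_x$ identifies
$\mathcal C(x)$ with the homotopy fiber of the inclusion
$S_{u(x)}\subset\Omega_{u(x)}$, which is nonempty and $(d-1)$-connected by
Lemma 3.4. So Lemma 2.1 provides a continuous family of short paths
$\gamma'_x$ from $1$ to $u(x)$. We take
$v_j(x)=\gamma'_x((j-1)/r)^{-1}\gamma'_x(j/r)$.
\end{proof}

\section{Proof of Theorem 1.1}

The main step toward the upper bound is a factorization up to a diagonal
matrix. Below, $d\geq2$ and $q\geq1$ are as in Theorem 1.1. In particular,
$d\leq2q(n-1)+1$.

\begin{thm}
Let $f\colon X\to\SL_n(\C)$ be null-homotopic and continuous (resp.,
holomorphic), where $X$ is metrizable (resp., Stein) of dimension $\leq d$.
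Then
\[
f=M_1\cdots M_{2q+4}\,D
\]
with continuous (resp., holomorphic) maps $M_j$, alternately into $U^-$ and
$U^+$, and a null-homotopic map $D$ into $T$ of the same kind. If $n=2$, we can
also require that $M_2,M_4,\dots,M_{2q+2}$ are nowhere all equal to $1$.
\end{thm}

\begin{proof}
Consider first the continuous case. By the Gram--Schmidt process, $f=ub$, where
$u\colon X\to\SU(n)$ is null-homotopic and $b$ is upper triangular with
positive diagonal. Write $u=v_1\cdots v_{2q+3}$ as in Proposition 3.1. If
$|v|<\pi$, then a scalar multiple of $v$ has positive definite real part. So
all principal minors of $v$ are nonzero, and $v$ lies in both $U^-TU^+$ and
$U^+TU^-$. Use the first Gauss decomposition for odd $j$ and the second for
even $j$. Move the diagonal factors to the right and merge adjacent factors of
the same type. This gives the required form. The map $D$ is null-homotopic
because $\{|v|<\pi\}$ is contractible.

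Let $\mathbb A=(U^-\times U^+)^{q+1}$, an affine space. For $g\in\SL_n(\C)$ put
\[
F(g)=\{(M_1,\dots,M_{2q+2})\in\mathbb A:\
(M_1\cdots M_{2q+2})^{-1}g\in U^-TU^+\}.
\]
The last two factors and $D$ are holomorphic functions of $g$ and a point of
$F(g)$. Hence representations $f=M_1\cdots M_{2q+4}D$ correspond to sections of
the open set $\{(x,M):M\in F(f(x))\}\subset X\times\mathbb A$. If $n=2$, let
$\Sigma\subset\mathbb A$ be the subspace $M_2=M_4=\dots=M_{2q+2}=1$, which has
real codimension $2q+2>d$. If $n>2$, let $\Sigma=\emptyset$. Around the section
just constructed, choose open balls in $F(f(x))$ with continuously varying
radius. Their complements of $\Sigma$ are $(d-1)$-connected. By Lemma 2.1, our
section is homotopic to a section of
\[
Z=\{(x,M):M\in F(f(x))\setminus\Sigma\}.
\]
This proves the continuous case. For the holomorphic case we need the next
lemma.

\begin{lem}
Each $F(g)\setminus\Sigma$ is a connected Oka manifold.
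\end{lem}

\begin{proof}
Let $E^{\pm}$ be the complete flag fixed by $U^{\pm}$. Put $E_0=E^-$ and
$E_{2q+3}=gE^+$. For $1\leq j\leq 2q+2$ put $E_j=M_1\cdots M_jE^{\pm}$, with
the sign $+$ for odd $j$. The group $U^\mp$ acts simply transitively on the
flags opposite to $E^\mp$. Therefore $F(g)$ is identified with the variety of
chains $E_0,\dots,E_{2q+3}$ with the given ends in which consecutive flags are
opposite. It is a nonempty Zariski open subset of $\mathbb A$, and so is
$F(g)\setminus\Sigma$. Both are thus connected.

Fix $1\leq j\leq2q+2$ and $1\leq a<n$. Forget the $a$-dimensional member
$E_j^a$ of $E_j$, together with the two transversality conditions involving it.
The resulting variety $Y$ is the complement of an ample divisor in a product of
flag varieties, so it is affine. The forgotten member varies in the projective
line $\mathbb P(E_j^{a+1}/E_j^{a-1})$, and each of the two conditions excludes
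exactly one point of this line. Thus $F(g)$ is the complement of two sections
in a $\mathbb P^1$-bundle over $Y$. The vector fields on the fibers that vanish
on the sum of these two sections form a line bundle over $Y$, which is
generated by its global sections. Every such section is a complete vector field
on $F(g)$, and we can choose it nonzero at any prescribed point of $F(g)$.

The directions obtained for different $j$ and $a$ generate the tangent space
under Lie brackets, since the simple root vectors generate the Lie algebra of
$U^-$. On the other hand, the spaces spanned at the points of a manifold by all
complete fields are permuted by automorphisms. Differentiating along flows, we
see that they contain the values of all iterated brackets of complete fields.
So complete fields span every tangent space of $F(g)$, and (S3) settles the
case $n>2$.

For $n=2$, the set $\Sigma$ is given by $E_0=E_2=\dots=E_{2q+2}$. The fields
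with odd $j$ preserve it. For even $j$, use only the sections over $Y$ that
vanish where the remaining even flags all equal $E_0$. The corresponding fields
vanish on $\Sigma$. All these fields are complete on $F(g)\setminus\Sigma$.
They span the tangent space wherever at least two of $E_2,\dots,E_{2q+2}$
differ from $E_0$. If only one differs, then one of our flows moves another
away from $E_0$, because $q\geq1$. By invariance under automorphisms, complete
fields span the tangent space at such a point too, and (S3) applies.
\end{proof}

Now let $X$ be Stein and $f$ holomorphic. The set $F(g)\setminus\Sigma$ depends
only on the flag $gE^+$. For $l\in U^-$, the substitution $M_1\mapsto lM_1$
maps it onto $F(lg)\setminus\Sigma$. So this family is holomorphically trivial
over each $U^-$-orbit of flags, that is, over each Schubert cell. Stratify $X$
so that $x\mapsto f(x)E^+$ sends each stratum into one cell, and triangulate it
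as in (S1).

By the continuous case, $Z$ has a section over $X^{(d)}$ for which $D$ is
null-homotopic. Lemma 2.2 gives a section over $X$ that agrees with it on
$X^{(1)}$. The corresponding $D\colon X\to T$ is trivial on fundamental groups,
hence null-homotopic. By Lemma 4.2 and (S4), this section is homotopic to a
holomorphic one.
\end{proof}

\medskip\noindent
{\em Proof of Theorem $1.1$.} (a) All maps in this part belong to the category
under consideration. Fix an antidiagonal matrix $w\in\SL_n(\C)$. We claim that
$Dw=L_1UL_2$, where $L_1,L_2\in U^-$ and $U\in U^+$ depend holomorphically on
$D\in T$.

Let $\Delta_a$ be the minor formed by the first $a$ rows and the last $a$
columns. By the Gauss decomposition, $U^-TwU^-$ is the set on which
$\Delta_1,\dots,\Delta_{n-1}$ are nonzero, and these minors determine the
$T$-component. So it suffices to find $U\in U^+$ with prescribed values of
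these minors. Fix the lower right $(n-1)\times(n-1)$ block $U'$ of $U$ so that
its own minors $\Delta_a(U')$ are nonzero. This is possible by induction on
$n$. Then $\Delta_a(U)$ is a linear form in $U_{1,n+1-a},\dots,U_{1,n}$, in
which $U_{1,n+1-a}$ has the coefficient $\Delta_{a-1}(U')\neq0$ (with
$\Delta_0=1$). This triangular system is solvable, and the claim follows.

Apply Theorem 4.1 to $fw^{-1}$. Since $L=(Dw)^{-1}M_{2q+4}(Dw)$ takes values in
$U^-$, we obtain a factorization of length $2q+5$:
\[
f=M_1\cdots M_{2q+3}\,Dw\,L
=M_1\cdots M_{2q+2}\,(M_{2q+3}L_1)\,U\,(L_2L).
\]

For $n=2$, apply Theorem 4.1 to $f$ itself. Write
$\delta(t)=\operatorname{diag}(e^t,e^{-t})$, so that $D=\delta(\phi)$ for some
function $\phi$. The off-diagonal entries $x_2,x_4,\dots,x_{2q+2}$ of the
corresponding $M_j$ have no common zero. Hence $\phi=\sum c_jx_j$ for suitable
functions $c_j$. In the holomorphic case this follows from Cartan's Theorem B.
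Move each $\delta(c_jx_j)$ to the left until it stands next to $M_j$. This
multiplies the off-diagonal entries by invertible functions, so the argument of
$\delta$ is still a multiple $cx$ of the entry $x$ beside it. With
$\lambda=e^{cx}$ we have
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\delta(cx)=
\begin{pmatrix}1&0\\ \frac{1-\lambda}{x}&1\end{pmatrix}
\begin{pmatrix}1&x/\lambda\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \frac{\lambda(\lambda-1)}{x}&1\end{pmatrix},
\]
and $(\lambda-1)/x$ is an entire function of $c$ and $x$. The two outer factors
merge with $M_{j-1}$ and $M_{j+1}$. Thus $D$ disappears, and the length is
$2q+4$.

\medskip
(b) Let $k=\lfloor d/(2n-2)\rfloor$. We already know that $K\geq4$, so we may
assume $k\geq1$. The orthogonal projections in $Q$ form a copy of
$\C P^{n-1}$. Put $A=(\C P^{n-1})^k\subset Q^k$. Let $Q_m\subset Q$ consist of
the idempotents supported in the upper left $(m+1)\times(m+1)$ block, so that
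$\dim Q_m=2m$. Let $B$ be the union of the products
$Q_{m_1}\times\dots\times Q_{m_k}$ with $\sum m_j=n-1$. Then $A\cap B$ is the
$(2n-2)$-skeleton of $A$. Consider
\begin{align*}
X&=(Q^k\times\{0,\dots,k\})\cup(B\times\C),\\
X_0&=(A\times\{0,\dots,k\})\cup((A\cap B)\times[0,k]).
\end{align*}
The Stein space $X$ and the compactum $X_0\subset X$ both have dimension
$\max\{k(2n-2),2n-1\}$. This is at most $d$, since $d\neq2n-2$. The map $f$ of
\eqref{example} is holomorphic, it is null-homotopic (contract $z$ to $0$), and
it equals $1$ when $z$ is an integer. It suffices to show that $f|X_0$ has no
continuous factorization of length $2k+3$.

We use rational cohomology. A family $\lambda$ of based loops in
$\mathrm{GL}_n(\C)$, parametrized by $A$, defines a map
$A\times S^1\to\C^n\setminus0$, $(a,s)\mapsto\lambda_a(s)e_1$. This map pulls
the generator of $H^{2n-1}(\C^n\setminus 0)$ back to $c(\lambda)\times[S^1]$,
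where $c(\lambda)\in H^{2n-2}(A)$. The class $c(\lambda)$ is additive under
concatenation of loops, and hence under pointwise multiplication.

The map $(p,s)\mapsto e^{2\pi isp}e_1$ from $\C P^{n-1}\times S^1$ to
$S^{2n-1}$ has degree $\pm1$, since it takes every value other than $e_1$
exactly once. Let $y_j\in H^2(A)$ come from the generator of the $j$-th factor.
For the family $\omega_a(s)=f(a,s)$, $0\leq s\leq1$, we get
\begin{equation}\label{nonzero}
c(\omega)=\pm\sum_{j=1}^k y_j^{\,n-1},\qquad
c(\omega)^k=\pm k!\prod_{j=1}^k y_j^{\,n-1}\neq0.
\end{equation}

Suppose now that $M_1\cdots M_{2k+3}=1$ on $A$. Join $(1,\dots,1)$ to
$(M_1,\dots,M_{2k+3})$ in the affine space of factors and multiply out. This
gives a family of loops $\lambda$, whose homotopy class does not depend on the
choice of the joining paths. We claim that
\begin{equation}\label{zero}
c(\lambda)^k=0.
\end{equation}
Conjugating each loop by the path of its last factor does not change the
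homotopy class, and it merges the last factor with the first. So we may assume
that there are only $2k+2$ factors. Put $P_j=M_1\cdots M_j$, and define vectors
$\xi_j=P_{2j}e_1$ and covectors $\eta_j=e_1^{\top}P_{2j}^{-1}$. Upper factors
fix $e_1$ and lower factors fix $e_1^{\top}$. Therefore
\[
\xi_0=\xi_{k+1}=e_1,\quad \eta_0=e_1^{\top},\quad
\eta_j(\xi_j)=\eta_j(\xi_{j+1})=1\quad(0\leq j\leq k).
\]
Let $V$ be the affine variety of all $(\xi_1,\eta_1,\dots,\xi_k,\eta_k)$
satisfying these equations. If we omit the last equation $\eta_k(e_1)=1$, we
get a tower of $2k$ affine bundles of rank $n-1$. This is an irreducible
variety of dimension $k(2n-2)$. The last equation does not hold on it
identically: take $\xi_j=e_1$ and $\eta_j=e_1^\top$ for $j<k$,
$\xi_k=e_1+e_2$ and $\eta_k=e_2^\top$. Hence $\dim V<k(2n-2)$, and
$H^{k(2n-2)}(V)=0$ by (S2).

At every point of $V$, the closed polygon $\xi_0\xi_1\dots\xi_{k+1}$ avoids
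$0$, because each side lies in a hyperplane $\eta_j=1$. If we switch on the
factors one at a time, linearly, then $\lambda_a(s)e_1$ traces exactly this
polygon. So $c(\lambda)$ is pulled back from $V$, which proves \eqref{zero}.

Finally, assume that $f|X_0$ has a factorization of length $2k+3$. For
$t=0,\dots,k$, its restriction to $A\times\{t\}$ gives a family of loops
$\lambda_t$ as above. Its restriction to $(A\cap B)\times[0,t]$ shows that,
over $A\cap B$, the family $\lambda_t$ is homotopic to $\lambda_0$ followed by
$t$ copies of $\omega$. The restriction map
$H^{2n-2}(A)\to H^{2n-2}(A\cap B)$ is injective, so
$c(\lambda_t)=c(\lambda_0)+t\,c(\omega)$. By \eqref{zero}, the polynomial
$(c(\lambda_0)+t\,c(\omega))^k$ vanishes at $k+1$ values of $t$. Its
coefficient of $t^k$, which is $c(\omega)^k$, must then be zero. This
contradicts \eqref{nonzero}. \qed

\end{document}
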